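\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\sO}{\mathcal O}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sA}{\mathcal A}
\newcommand{\sL}{\mathcal L}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
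\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\NL}{NL}

\begin{document}

\title{Rational and Du~Bois singularities on foliated varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the singularities of a foliation constrain those of the variety that carries it. A normal variety of any dimension with a terminal foliation of codimension one is klt. If the foliation is canonical, then the variety has rational singularities as soon as it is Cohen--Macaulay or $\bQ$-Gorenstein, and under similar hypotheses its invariant divisors are Du~Bois. In the presence of a log canonical foliation of codimension $q$, log canonicity of a $\bQ$-Gorenstein variety and the Du~Bois property of a Cohen--Macaulay variety can be tested in codimension $q+1$. This bound is sharp.
\end{abstract}

\subjclass[2020]{14B05, 14E30, 14J17, 32S65}
\keywords{Foliations, rational singularities, Du Bois singularities, log canonical pairs}

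\maketitle

\section{Introduction}

Foliations, like varieties, are called terminal, canonical or log canonical according to the behavior of their canonical divisor under birational maps. These conditions involve only $K_\sF$, so it is not clear that they say anything about the underlying variety $X$. In codimension at least two they may indeed say nothing: for any normal variety $V$, the fibers of $V\times\bA^r\to V$ form a canonical foliation. In codimension one this construction produces no singularities, because a normal curve is smooth. This raises the question whether a canonical foliation of codimension one forces $X$ to have mild singularities.

For surfaces, McQuillan's classification \cite{McQ} answers the question affirmatively. In higher dimension it is customary to impose conditions on $X$ and on $\sF$ separately; see for instance \cite[Theorem 7.1]{Spi}, \cite{CS21}, \cite{SS} and \cite[Theorem 4.6]{CS26}. On threefolds the two kinds of singularities can be compared by means of Cano's resolution theorem \cite{Can}, as is done in \cite{CS21}. We make the comparison in every dimension, without resolving the foliation and without assuming that its leaves are algebraic.

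Our first result applies to foliations of any codimension. We write $\Delta^{\tr}$ for the part of a divisor $\Delta$ supported on non-invariant components.

\begin{introthm}[Corollary \ref{cor.purity}]
Let $(\sF,B)$ be a log canonical foliated pair of codimension $q$ on a normal variety $X$, and let $\Delta$ be a boundary with $\Delta^{\tr}\le B$.
\begin{enumerate}
\item[(a)] If $K_X+\Delta$ is $\bQ$-Cartier and $(X,\Delta)$ is log canonical in codimension $q+1$, then $(X,\Delta)$ is log canonical.
\item[(b)] If $\Delta$ is reduced, $\sO_X(-\Delta)$ is Cohen--Macaulay and $(X,\Delta)$ is a Du~Bois pair in codimension $q+1$, then $(X,\Delta)$ is a Du~Bois pair.
\end{enumerate}
If $B=0$ and $\sF$ is canonical, then $q+1$ may be replaced by $q$.
\end{introthm}

Both bounds are sharp by Example \ref{ex.sharp}. Theorem A is deduced from a statement about pluricanonical forms, in which $X$ is only required to be normal.

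\begin{introthm}[Theorem \ref{thm.purity}]
With $X,\sF,B,\Delta$ as above, let $s$ be an $m$-canonical form on $X$ with poles bounded by $m\Delta$. Then every component of the locus over which $s$ acquires worse than logarithmic poles has codimension at most $q+1$. If $B=0$ and $\sF$ is canonical, the codimension is at most $q$.
\end{introthm}

For a canonical foliation with $q=1$ there is nothing left to test, and we obtain the following.

\begin{introthm}[Corollary \ref{cor.invariant}]
Let $\sF$ be a canonical foliation of codimension one on a normal variety $X$, and let $D$ be any reduced invariant divisor. If $K_X+D$ is $\bQ$-Cartier, then $(X,D)$ is log canonical and $D$ is Du~Bois. If $\sO_X(-D)$ is Cohen--Macaulay, then $(X,D)$ is a Du~Bois pair.
\end{introthm}

For the variety itself, logarithmic poles can be excluded as well.

\begin{introthm}[Theorem \ref{thm.canonical}]
Let $X$ be a normal variety carrying a canonical foliation of codimension one. Then every differential form on the smooth locus of $X$ extends to any resolution. If $X$ is Cohen--Macaulay, it has rational singularities. If $K_X$ is $\bQ$-Cartier, then $X$ is klt.
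\end{introthm}

Thus, for example, the klt hypothesis in \cite[Theorem 7.1]{Spi} follows from the other hypotheses. In the terminal case no assumption on $X$ is needed.

\begin{introthm}[Theorem \ref{thm.terminal}]
Let $X$ be a normal variety carrying a terminal foliation of codimension one. Then $K_X$ is $\bQ$-Cartier and $X$ is klt. In particular, $X$ has rational singularities.
\end{introthm}

One case remains unsettled. If $\sF$ is canonical but not terminal and $K_X$ is not $\bQ$-Cartier, we do not prove that $X$ is Cohen--Macaulay; see Conjecture \ref{conj}.

The closest earlier result in arbitrary dimension that we know of is \cite[Theorem 1.10]{CHL}. It treats algebraically integrable foliations, and derives properties of $X$ from the singularities of $tK_\sF+(1-t)K_X$. Our hypotheses concern the discrepancies of the foliation alone. The proofs combine the minimal model program, used as in the construction of dlt modifications \cite{Fuj}, with adjunction for foliations in the sense of \cite{CS25} and with the positivity theorems of \cite{CP} and \cite{GT}. The statements on Du~Bois singularities then follow from \cite{KK}, \cite{KSS} and \cite{KS}.

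\section{Definitions and basic properties}

\subsection{Notation}
All varieties are defined over $\mathbb C$. A \emph{boundary} is a $\bQ$-divisor with coefficients in $[0,1]$. A property holds \emph{in codimension $c$} if it holds outside a closed subset of codimension greater than $c$. A dominant quasi-finite morphism of normal varieties is \emph{quasi-\'etale} if it is \'etale in codimension one. For singularities of pairs we follow \cite{KM}.

\subsection{Foliated pairs}
A \emph{foliation} on a normal variety $X$ is a saturated subsheaf $\sF\subseteq T_X$ closed under the Lie bracket. We denote its rank by $r$ and its codimension by $q=\dim X-r$. Its canonical divisor is $K_\sF=-\Div\xi$, where $\xi$ is a nonzero rational section of $\det\sF$. We view $\xi$ as a rational $r$-vector field.

A prime divisor $E$ is \emph{invariant} if the local sections of $\sF$ are tangent to $E$. We set $\eps(E)=0$ in this case and $\eps(E)=1$ otherwise. For $\Delta=\sum d_iE_i$ we put $\Delta^{\tr}=\sum\eps(E_i)d_iE_i$.

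\begin{definition}
A \emph{foliated pair} $(\sF,B)$ consists of a foliation and an effective $\bQ$-divisor such that $K_\sF+B$ is $\bQ$-Cartier. For a birational morphism $\pi:Y\to X$ from a normal variety, with induced foliation $\sF_Y$, write
\[
K_{\sF_Y}=\pi^*(K_\sF+B)+\sum a(E)E,\qquad A(E)=a(E)+\eps(E).
\]
The pair is \emph{log canonical} if $A(E)\ge0$ for every divisor $E$ over $X$. When $B=0$, we call $\sF$ \emph{canonical}, \emph{terminal} or \emph{log terminal} if $a(E)\ge0$, $a(E)>0$ or $A(E)>0$, respectively, for every exceptional $E$.
\end{definition}

In particular, $K_\sF$ is $\bQ$-Cartier whenever $\sF$ is called canonical, terminal or log terminal. The correction term $\eps(E)$ is explained by logarithmic forms.

\begin{lemma}\label{lem.logforms}
Let $E$ be a prime divisor on a normal variety with a foliation $\sF$. At the generic point of $E$, let $\sA\subseteq\Omega^1(\log E)$ be the annihilator of $\sF$. Then $E$ is invariant if and only if $\sA$ contains a form with nonzero residue, and
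\[
\det\big(\Omega^1(\log E)/\sA\big)=\sO(K_\sF+\eps(E)E).
\]
\end{lemma}

\begin{proof}
Let $x$ be a local equation of $E$. Since $\sF$ is saturated, $\Omega^1\to\sF^\vee$ is surjective at the generic point of $E$. Hence $\Omega^1(\log E)/\sA=\sF^\vee+\sO\cdot(dx/x)|_\sF$. If $E$ is invariant, then $(dx/x)|_\sF$ lies in $\sF^\vee$. It is then the restriction of a regular form $\beta$, and $dx/x-\beta\in\sA$. If $E$ is not invariant, then $dx|_\sF$ is part of a basis of $\sF^\vee$. Both assertions follow.
\end{proof}

Suppose that $B=0$ and $\xi$ generates $\det\sF$. Then $-a(E)$ is the smallest order along $E$ of the values of $\xi$ on regular $r$-forms. By the lemma, $-A(E)$ is the smallest order of its values on logarithmic $r$-forms.

\begin{lemma}\label{lem.covers}
Let $\rho:X'\to X$ be a dominant quasi-finite morphism of normal varieties, and let $\sF'$ be the foliation induced by $\sF$.
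\begin{enumerate}
\item[(a)] If a prime divisor $E'$ lies over $E$ with ramification index $e$, then $\eps(E')=\eps(E)$. At the generic point of $E'$ we have $K_{\sF'}=\rho^*K_\sF+\eps(E)(e-1)E'$.
\item[(b)] If $\rho$ is quasi-\'etale and $\sF$ is canonical or log terminal, then so is $\sF'$.
\end{enumerate}
\end{lemma}

\begin{proof}
At the generic point of $E'$ we have $\rho^*\Omega^1(\log E)=\Omega^1(\log E')$, and residues are multiplied by $e$. So (a) follows from Lemma \ref{lem.logforms}. For (b), the valuation of an exceptional divisor $E'$ over $X'$ restricts to $e\cdot\ord_E$ for some exceptional divisor $E$ over $X$. Applying (a) on suitable models gives $A(E')=eA(E)$. Therefore the conditions $A\ge\eps$ and $A>0$ are both inherited.
\end{proof}

\subsection{Rational and Du~Bois singularities}
We refer to \cite[Chapter 6]{Kol} for Du~Bois singularities and Du~Bois pairs. We will use them only through the following criteria.

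\begin{theorem}\label{thm.criteria}
Let $X$ be a normal variety, $D$ a reduced divisor, possibly zero, and $\mu:\widetilde X\to X$ a log resolution of $(X,D)$. Let $G$ be the sum of the strict transform of $D$ and the reduced exceptional divisor.
\begin{enumerate}
\item[(a)] \textup{(Kempf, see \cite[Lemma 5.12]{KM})} If $X$ is Cohen--Macaulay and $\mu_*\omega_{\widetilde X}=\omega_X$, then $X$ has rational singularities.
\item[(b)] \textup{(\cite{KSS} for $D=0$, \cite[Theorem D]{KS} in general)} If $\sO_X(-D)$ is Cohen--Macaulay, then $(X,D)$ is a Du~Bois pair if and only if $\mu_*\omega_{\widetilde X}(G)=\omega_X(D)$.
\item[(c)] \textup{(\cite[Theorem 1.4]{KK})} If $(X,\Delta)$ is log canonical, then $X$ and all unions of log canonical centers are Du~Bois.
\end{enumerate}
\end{theorem}

The next three examples show the limits of what can be true.

\begin{example}[The bounds are sharp]\label{ex.sharp}
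For $k\ge2$, let $V_k\subseteq\bA^{k+1}$ be the cone over a smooth hypersurface of degree $k+2$. Its vertex is an isolated Gorenstein singularity that is neither log canonical nor Du~Bois.

On $V_{q+1}\times\bA^{r-1}$, with coordinates $u_i$ on the second factor, let $\sF$ be generated by the Euler field and the $\partial/\partial u_i$. Their wedge product $\xi$ generates $\det\sF$. For a linear form $\ell\neq0$ we have $\xi(d\ell/\ell,du_1,\dots,du_{r-1})=1$, so $\sF$ is log canonical. It has codimension $q$, and the singular locus of the variety has codimension $q+1$.

Likewise, for $q\geq2$, the foliation on $V_q\times\bA^r$ generated by the $\partial/\partial u_i$ is canonical, because $\xi(du_1,\dots,du_r)=1$. Here the singular locus has codimension $q$.
\end{example}

\begin{example}[Theorem A(b) needs a depth hypothesis]
Let $C$ be a smooth projective curve of genus at least two, and let $M$ be an ample line bundle on an abelian variety $T$ of positive dimension. Let $X$ be the cone over $C\times T$ with respect to $L=\omega_C\boxtimes M$. Since $H^1(L)\ne0$, the vertex is not Du~Bois \cite[Theorem 2.5]{GKb}.

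Let $\sF$ be the foliation defined by $X\dashrightarrow C$. On the standard resolution $Y$, with exceptional divisor $E$, we have $K_{Y/C}+E\sim0$, and $T_{Y/C}(-\log E)$ is a subbundle of $T_Y(-\log E)$. So $\sF$ is a log canonical foliation of codimension one, while $X$ is smooth in codimension two.
\end{example}

\begin{example}[A canonical foliation with $K_X$ not $\bQ$-Cartier]\label{ex.toric}
Let $X$ be any toric variety, with coordinates $x_1,\dots,x_n$ on the torus. Define $\sF$ by $\sum\lambda_i\,dx_i/x_i$, where the $\lambda_i$ are linearly independent over $\bQ$. Then $\det\sF$ is generated by a torus-invariant polyvector $\xi$. Since $\xi(dx_2/x_2,\dots,dx_n/x_n)$ is a nonzero constant, $A(E)\ge0$ for all $E$.

If $\ord_Ex_i\neq0$ for some $i$, then $E$ is invariant by Lemma \ref{lem.logforms}, so $a(E)\geq0$. Otherwise the center of $E$ meets the torus, where $\sF$ is regular, and again $a(E)\ge0$. Hence $\sF$ is canonical.
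\end{example}

\section{An adjunction inequality}

Cascini and Spicer define a different for foliations in \cite{CS25}. We need to compare it with the usual different, in a situation where the boundary may have invariant components. We give a direct proof.

Let $E$ be a normal prime divisor on a variety with a foliation $\sF$. We denote by $\sF_E$ the foliation on $E$ that equals $\sF|_E\cap T_E$ at the generic point. Its rank is $r-\eps(E)$.

\begin{proposition}\label{prop.adjunction}
Let $(Y,\Gamma)$ be a $\bQ$-factorial dlt pair, $\sF$ a foliation on $Y$, and $E$ a component of $\lfloor\Gamma\rfloor$. Let $D_E$ be the different, so that $(K_Y+\Gamma)|_E\sim_\bQ K_E+D_E$. Then
\[
(K_\sF+\Gamma^{\tr})|_E\sim_\bQ K_{\sF_E}+D_E^{\tr}+\Theta_E
\]
with $\Theta_E$ effective. Here $D_E^{\tr}$ is formed with respect to $\sF_E$.
\end{proposition}

\begin{proof}
Put $\eps=\eps(E)$ and $\Gamma'=\Gamma-E$. Choose a rational section $\eta$ of $\det\sF$ of order exactly $\eps$ along $E$. Then $R=\eps E-\Div\eta$ represents $K_\sF+\eps E$ and does not contain $E$. Define
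\[
\eta_E=\eta|_E\quad\text{if }\eps=0,\qquad \eta_E=(\iota_{dx/x}\eta)|_E\quad\text{if }\eps=1,
\]
where $x$ is a local equation of $E$. This is a nonzero rational section of $\det\sF_E$, independent of $x$. We take $K_{\sF_E}=-\Div\eta_E$ and check that
\begin{equation}\label{eq.goal}
R|_E-K_{\sF_E}+\Gamma'^{\,\tr}|_E\ \ge\ D_E^{\tr}
\end{equation}
at each prime divisor $P\subseteq E$.

The pair $(Y,E)$ is plt. Near a general point of $P$ there is therefore an analytic cyclic cover $\widetilde Y\to Y$, \'etale in codimension one, such that $\widetilde Y$ and the preimage $\widetilde E$ of $E$ are smooth; see \cite[Sections 3.3 and 4.1]{Kol}. Let $m$ be the ramification index of $\widetilde E\to E$ along the preimage $\widetilde P$ of $P$. Then
\begin{equation}\label{eq.different}
\operatorname{coeff}_PD_E=\frac{m-1+\ord_{\widetilde P}(\widetilde\Gamma'|_{\widetilde E})}{m}\le1,
\end{equation}
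where the inequality holds because $(E,D_E)$ is dlt.

Choose coordinates with $\widetilde E=\{x=0\}$ and $\widetilde P=\{x=y=0\}$. Write $\eta=hx^\eps\xi$, where $\xi$ generates the determinant of the foliation on $\widetilde Y$. Then $R$ pulls back to $-\Div h$. Moreover $\eta_E=h|_{\widetilde E}\,\xi_E$, where $\xi_E$ is $\xi|_{\widetilde E}$ or $(\iota_{dx}\xi)|_{\widetilde E}$ according as $\eps=0$ or $\eps=1$. The polyvector $\xi_E$ is regular on $\widetilde E$. Let $o\ge0$ be its order along $\widetilde P$. The local formula of Lemma \ref{lem.covers}(a), applied to $\widetilde E\to E$, gives
\begin{equation}\label{eq.foliated}
\operatorname{coeff}_P\big(R|_E-K_{\sF_E}\big)=\frac{o+\eps(P)(m-1)}{m}.
\end{equation}
This proves \eqref{eq.goal} at $P$ if $P$ is invariant. Together with \eqref{eq.different}, it also proves \eqref{eq.goal} if no invariant component of $\Gamma'$ contains $P$.

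In the remaining case $P$ is not invariant and lies on an invariant component of $\Gamma'$. Let $f$ be a reduced equation of the preimage of that component. By invariance, $f$ divides $\iota_{df}\xi$. Hence $\bar f=f|_{\widetilde E}$ divides $\iota_{d\bar f}\xi_E$. Near a general point of $\widetilde P$, the function $\bar f$ is a unit times $y^k$ with $k\ge1$. It follows that $y$ divides $\iota_{dy}\xi_E$. Since $\widetilde P$ is not invariant, this forces $o\ge1$. Thus \eqref{eq.foliated} is at least $1$, and \eqref{eq.goal} follows from \eqref{eq.different}.
\end{proof}

\begin{corollary}\label{cor.fibers}
In the situation of Proposition \ref{prop.adjunction}, let $E\to Z$ be a projective surjective morphism. Let $W$ be a connected component of a general fiber, and put $D_W=D_E|_W$. Then $(W,D_W)$ is dlt and $(K_Y+\Gamma)|_W\sim_\bQ K_W+D_W$. Moreover, there is a foliation $\sG$ on $W$ of rank at least $r-\eps(E)-\dim Z$ such that
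\[
(K_\sF+\Gamma^{\tr})|_W\sim_\bQ K_\sG+D_W^{\tr}+\Theta
\]
with $\Theta$ effective.
\end{corollary}

\begin{proof}
The assertions about $(W,D_W)$ are standard. Outside a subset of codimension two in $W$, the morphism $E\to Z$ is smooth and $\sF_E$ is a subbundle of $T_E$. There we define
\[
\sG=\ker\big(\sF_E|_W\to N_{W/E}\simeq\sO_W^{\oplus\dim Z}\big).
\]
This sheaf is saturated in $T_W$ and satisfies the rank bound. The determinant of a subsheaf of a trivial bundle has effective dual, so $K_{\sF_E}|_W-K_\sG$ is linearly equivalent to an effective divisor. Finally, an $\sF_E$-invariant component of $D_E$ cuts out $\sG$-invariant divisors on $W$. Thus $D_W^{\tr}\le D_E^{\tr}|_W$, and we conclude by Proposition \ref{prop.adjunction}.
\end{proof}

\section{Results of Campana--P\u aun and Guenancia--Taji for foliations}

Let $D$ be a boundary on a normal projective variety $W$. The orbifold cotangent sheaf $\Omega^1_{(W,D)}$ is a reflexive sheaf on a suitably ramified finite Galois cover $\rho:\widehat W\to W$, called an adapted cover. In codimension one it agrees with $\rho^*\Omega^1_W$ away from $D$. Over a general point of a component $\{y=0\}$ of $D$ with coefficient $b$, it is generated by the pullbacks of $y^{-b}dy$ and of the regular forms. Its first Chern class is $\rho^*(K_W+D)$.

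\begin{theorem}\label{thm.orbifold}
Let $(W,D)$ be a projective log canonical pair.
\begin{enumerate}
\item[(a)] \textup{(\cite[Theorem 1.3]{CP})} Suppose $(W,D)$ is log smooth and $K_W+D$ is pseudo-effective. Then $c_1(\mathcal Q)\cdot\rho^*\gamma\ge0$ for every quotient $\mathcal Q$ of $\Omega^1_{(W,D)}$ and every movable curve class $\gamma$ on $W$.
\item[(b)] \textup{(\cite[Theorem A]{GT})} If $K_W+D$ is ample, then $\Omega^1_{(W,D)}$ is slope semistable with respect to $\rho^*(K_W+D)$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop.positivity}
Let $(W,D)$ be a projective dlt pair of dimension $d\ge1$, and let $\sG$ be a foliation on $W$.
\begin{enumerate}
\item[(a)] If $K_W+D$ is pseudo-effective, then $(K_\sG+D^{\tr})\cdot H^{d-1}\ge0$ for every ample $H$.
\item[(b)] If $K_W+D$ is big and $K_\sG+D^{\tr}+\Theta\sim_\bQ0$ for some effective $\Theta$, then $\sG=0$.
\end{enumerate}
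\end{proposition}

\begin{proof}
Let $\mathcal Q$ be the torsion-free quotient of $\Omega^1_{(W,D)}$ that generically equals $\rho^*\sG^\vee$. Along an invariant component of $D$, the form $dy|_\sG$ is divisible by $y$. Along a non-invariant component it is part of a basis of $\sG^\vee$. Hence
\begin{equation}\label{eq.determinant}
c_1(\mathcal Q)=\rho^*(K_\sG+D^{\tr}).
\end{equation}

For (a), take a log resolution $\mu:W'\to W$. Let $D'$ be the sum of the strict transform of $D$ and the reduced exceptional divisor. Then $K_{W'}+D'$ is pseudo-effective. Apply Theorem \ref{thm.orbifold}(a) and \eqref{eq.determinant} on $W'$ with $\gamma=\mu^*H^{d-1}$.

For (b), we may replace $W$ by a small $\bQ$-factorialization. We may then replace $D$ by $(1-\delta)D$ and $\Theta$ by $\Theta+\delta D^{\tr}$, for a small rational $\delta>0$. Now $(W,D)$ is klt and of log general type, so it has a log canonical model \cite{BCHM}. The map to this model is a birational contraction, so the relation $K_\sG+D^{\tr}+\Theta\sim_\bQ0$ pushes forward to it. We may thus assume that $K_W+D$ is ample.

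If $\sG\ne0$, then Theorem \ref{thm.orbifold}(b) and \eqref{eq.determinant} give
\[
-\Theta\cdot(K_W+D)^{d-1}=(K_\sG+D^{\tr})\cdot(K_W+D)^{d-1}\ge\frac{\operatorname{rk}\sG}{d}(K_W+D)^d>0.
\]
This is impossible, since $\Theta$ is effective.
\end{proof}

\section{A purity theorem}

Throughout this section $X$ is a normal variety, $(\sF,B)$ is a log canonical foliated pair on $X$, and $\Delta$ is a boundary with $\Delta^{\tr}\le B$. We do not assume that $K_X+\Delta$ is $\bQ$-Cartier.

Given a projective birational morphism $\pi:Y\to X$, we write $\Gamma$ for the sum of $\pi_*^{-1}\Delta$ and all the exceptional prime divisors. By a \emph{fiber} of an exceptional prime divisor $E$ we mean a connected component of a very general fiber of $E\to\pi(E)$. It has positive dimension.

We start with two lemmas that do not involve the foliation. The first is standard, cf.\ \cite{Fuj}.

\begin{lemma}\label{lem.model}
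Suppose $X$ is affine. There is a projective birational morphism $\pi:Y\to X$ such that $(Y,\Gamma)$ is $\bQ$-factorial and dlt, and $K_Y+\Gamma$ is pseudo-effective on the fibers of every exceptional prime divisor.
\end{lemma}

\begin{proof}
Start with a log resolution and run a $(K+\Gamma)$-minimal model program over $X$ with scaling of an ample divisor $H$. If it terminates, its end product has the required properties.

Otherwise the scaling numbers $\lambda_i$ tend to $0$. Indeed, if they were bounded away from $0$, the sequence would be a program with scaling for a klt pair with big boundary, and would terminate by \cite[Corollary 1.4.2]{BCHM}. Let $Y$ be a model after which only flips occur. On the later model $Y_i$, the divisor $K+\Gamma+\lambda_iH$ is nef over $X$. So the class of $K_Y+\Gamma$ in $N^1(Y/X)$ is a limit of strict transforms of ample $\bQ$-divisors on the $Y_i$.

The $Y_i$ are isomorphic to $Y$ in codimension one. Hence each of these strict transforms is $\bQ$-linearly equivalent to an effective divisor that contains no exceptional prime divisor. Restricting to a fiber and passing to the limit proves the lemma.
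\end{proof}

\begin{lemma}\label{lem.negativity}
Let $\pi:Y\to X$ be projective and birational, with $X$ affine and $Y$ $\bQ$-factorial. Let $P\ne0$ be an effective exceptional $\bQ$-divisor. Then $P$ has a component $E$ such that $-P$ is big on the fibers of $E$.
\end{lemma}

\begin{proof}
Let $H$ be an ample Cartier divisor. The coherent sheaf $\pi_*\sO_Y(-H-\lceil P\rceil)$ has rank one, so it has a nonzero section. This gives a divisor $F\sim-H$ with $F\ge\lceil P\rceil$. Let $c>0$ be minimal with $cF\ge P$. Then some component $E$ of $P$ does not appear in $cF-P$. Now restrict the relation $-P\sim_\bQ cH+(cF-P)$ to a fiber of $E$.
\end{proof}

The model of Lemma \ref{lem.model} was built without reference to $\sF$. Nevertheless it is crepant for $(\sF,B)$.

\begin{proposition}\label{prop.crepant}
If $\pi:Y\to X$ is as in Lemma \ref{lem.model}, then $A(E)=0$ for every $\pi$-exceptional prime divisor $E$.
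\end{proposition}

\begin{proof}
Put $N=\sum A(E)E$, the sum running over the exceptional prime divisors. This divisor is effective, and
\[
K_{\sF_Y}+\Gamma^{\tr}+\pi_*^{-1}(B-\Delta^{\tr})=\pi^*(K_\sF+B)+N.
\]
Let $W$ be a fiber of any exceptional prime divisor. The divisor $\pi^*(K_\sF+B)$ is $\bQ$-linearly trivial on $W$, so Corollary \ref{cor.fibers} gives
\begin{equation}\label{eq.onfiber}
N|_W\sim_\bQ K_\sG+D_W^{\tr}+\Theta,\qquad\Theta\ge0.
\end{equation}
Since $K_W+D_W$ is pseudo-effective, Proposition \ref{prop.positivity}(a) shows that $N|_W$ has nonnegative degree. In particular $-N|_W$ is not big. By Lemma \ref{lem.negativity}, $N=0$.
\end{proof}

Let $m\geq1$, and let $s\neq0$ be a rational $m$-canonical form with $\Div_X(s)+m\Delta\ge0$. Define $\NL(s)\subseteq X$ to be the union of the centers of the divisors $E$ over $X$ with $\ord_E(s)<-m$.

Suppose $\pi:Y\to X$ is projective and birational with $(Y,\Gamma)$ log canonical. Write
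\begin{equation}\label{eq.poles}
\Div_Y(s)+m\Gamma=G-P,
\end{equation}
where $G$ and $P$ are effective and have no common component. Then $P$ is exceptional, and $\NL(s)=\pi(\operatorname{Supp}P)$. Indeed, the components of $P$ satisfy $\ord_E(s)<-m$, while log canonicity of $(Y,\Gamma)$ excludes such divisors away from $P$. Thus $\NL(s)$ is closed and has codimension at least two.

\begin{theorem}\label{thm.purity}
Every irreducible component $Z$ of $\NL(s)$ is the center of an exceptional divisor $E$ such that
\[
A(E)=0\qquad\text{and}\qquad\codim_XZ\le q+\eps(E).
\]
In particular $\codim_XZ\le q+1$. If $B=0$ and $\sF$ is canonical, then $\codim_XZ\le q$.
\end{theorem}

\begin{proof}
Replace $X$ by an affine neighborhood of the generic point of $Z$, and choose $\pi:Y\to X$ as in Lemma \ref{lem.model}. After shrinking $X$ again, every component of the divisor $P\neq0$ in \eqref{eq.poles} has center $Z$.

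By Lemma \ref{lem.negativity}, there is a component $E$ of $P$ such that $-P$ is big on a fiber $W$ of $E$. Since $G$ does not contain $E$, the divisor
\[
m(K_W+D_W)\sim_\bQ(G-P)|_W
\]
is big. On the other hand, $N=0$ by Proposition \ref{prop.crepant}. So $A(E)=0$, and \eqref{eq.onfiber} becomes $K_\sG+D_W^{\tr}+\Theta\sim_\bQ0$.

Proposition \ref{prop.positivity}(b) now yields $\sG=0$. By the rank bound in Corollary \ref{cor.fibers}, this means $\dim Z\ge r-\eps(E)$, which is the desired inequality. If $B=0$ and $\sF$ is canonical, then $0=A(E)\ge\eps(E)$, so $\eps(E)=0$.
\end{proof}

\begin{corollary}\label{cor.purity}
Put $c=q$ if $B=0$ and $\sF$ is canonical, and $c=q+1$ otherwise.
\begin{enumerate}
\item[(a)] If $K_X+\Delta$ is $\bQ$-Cartier and $(X,\Delta)$ is log canonical in codimension $c$, then it is log canonical.
\item[(b)] If $\Delta$ is reduced, $\sO_X(-\Delta)$ is Cohen--Macaulay and $(X,\Delta)$ is a Du~Bois pair in codimension $c$, then it is a Du~Bois pair.
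\end{enumerate}
\end{corollary}

\begin{proof}
For (a), choose $m$ with $m(K_X+\Delta)$ Cartier, and let $s$ be a local generator of the corresponding line bundle. Then $\NL(s)$ is the locus where $(X,\Delta)$ is not log canonical, and Theorem \ref{thm.purity} applies.

For (b), Theorem \ref{thm.criteria}(b) says that $(X,\Delta)$ is a Du~Bois pair on an open set exactly when $\NL(s)$ is empty for all local sections $s$ of $\omega_X(\Delta)$ there. By hypothesis each $\NL(s)$ has codimension greater than $c$. So each is empty by Theorem \ref{thm.purity}.
\end{proof}

\begin{corollary}\label{cor.invariant}
Let $\sF$ be a canonical foliation of codimension one, and let $D$ be a reduced invariant divisor. If $K_X+D$ is $\bQ$-Cartier, then $(X,D)$ is log canonical, and both $X$ and $D$ are Du~Bois. If $\sO_X(-D)$ is Cohen--Macaulay, then $(X,D)$ is a Du~Bois pair.
\end{corollary}

\begin{proof}
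We have $D^{\tr}=0$, and $(X,D)$ is log smooth in codimension one. Apply Corollary \ref{cor.purity} with $c=1$, and then Theorem \ref{thm.criteria}(c).
\end{proof}

\section{Rational singularities and foliations of codimension one}

Suppose now that $\sF$ has codimension one and that $\xi$ generates $\det\sF$. Contraction with $\xi$ identifies $\omega_X$ with the sheaf of reflexive $1$-forms that annihilate $\sF$. Both proofs in this section rest on this identification. We first recall three extension theorems.

\begin{theorem}\label{thm.extension}
Let $V$ be a normal variety and $\mu:\widetilde V\to V$ a resolution whose exceptional set is a simple normal crossing divisor $F$.
\begin{enumerate}
\item[(a)] \textup{(\cite[Theorems 1.4 and 1.5]{GKKP})} Suppose $(V,\Gamma)$ is log canonical, $\Gamma$ is reduced, and $\mu$ is a log resolution of the pair. Then reflexive forms with logarithmic poles along $\Gamma$ pull back to forms with logarithmic poles along $\mu_*^{-1}\Gamma+F$. If $V$ is klt, then reflexive forms pull back to regular forms.
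\item[(b)] \textup{(\cite[Theorem 3.1]{GKa})} We have $H^0(\widetilde V,\Omega^1_{\widetilde V}(\log F))=H^0(\widetilde V,\Omega^1_{\widetilde V})$.
\item[(c)] \textup{(\cite[Theorem 1.4]{KeS})} If $\mu_*\omega_{\widetilde V}=\omega_V$, then $\mu_*\Omega^p_{\widetilde V}$ is reflexive for every $p$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm.canonical}
Let $\sF$ be a canonical foliation of codimension one on a normal variety $X$, and let $\mu:\widetilde X\to X$ be a resolution. Then $\mu_*\Omega^p_{\widetilde X}$ is reflexive for every $p$. If $X$ is Cohen--Macaulay, it has rational singularities. If $K_X$ is $\bQ$-Cartier, then $X$ is klt.
\end{theorem}

\begin{proof}
The statement is local, so we may assume that $X$ is affine and $K_\sF\sim_\bQ0$.

\begin{claim}\label{claim.nopoles}
If $0\ne s\in H^0(X,\omega_X)$, then $\ord_E(s)\ge0$ for every divisor $E$ over $X$.
\end{claim}

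\begin{proof}[Proof of claim]
Let $\rho:X'\to X$ be the index one cover of $K_\sF$. By Lemma \ref{lem.covers}(b), the induced foliation is canonical. If $E'$ lies over $E$ with ramification index $e$, then $\ord_{E'}(\rho^*s)+1=e(\ord_E(s)+1)$. So we may replace $X$ by $X'$ and assume that $\det\sF$ has a generator $\xi$.

Take $\pi:Y\to X$ as in Lemma \ref{lem.model} with $\Delta=0$, so that $\Gamma$ is the reduced exceptional divisor. Let $E$ be a component of $\Gamma$. By Proposition \ref{prop.crepant} we have $A(E)=0$. Since $\sF$ is canonical, $E$ is invariant and $a(E)=0$. Hence, at the generic point of $E$, we can write $\xi=v_1\wedge\dots\wedge v_r$, where the $v_i$ are tangent to $E$ and restrict to a basis of $T_E$. In coordinates with $E=\{x=0\}$, the fields $x\partial_x,v_1,\dots,v_r$ form a basis of $T_Y(-\log E)$.

By Theorem \ref{thm.purity}, $\NL(s)$ is empty, so $s$ has at most a simple pole along $E$. Therefore the $1$-form $\alpha=\iota_\xi s$ is logarithmic along $E$, with residue $\pm s(x\partial_x,v_1,\dots,v_r)|_E$. This residue is nonzero exactly when $s$ has a pole along $E$.

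Thus $\alpha$ is a reflexive $1$-form on $Y$ with logarithmic poles along $\Gamma$. By Theorem \ref{thm.extension}(a), it stays logarithmic on a log resolution of $(Y,\Gamma)$, which we choose so that its exceptional set over $X$ is a simple normal crossing divisor. All poles of $\alpha$ are exceptional over $X$. By Theorem \ref{thm.extension}(b), applied to $X$, there are none.

It follows that $s$ is a section of $\omega_Y$. Since $Y$ is klt, Theorem \ref{thm.extension}(a) shows that $s$ is regular on every resolution of $Y$.
\end{proof}

The claim says that $\mu_*\omega_{\widetilde X}=\omega_X$. The first two assertions now follow from Theorems \ref{thm.extension}(c) and \ref{thm.criteria}(a).

Suppose that $K_X$ is $\bQ$-Cartier, and let $X'$ be a local index one cover of $K_X$. It carries a canonical foliation by Lemma \ref{lem.covers}(b). Applying the claim to a generator of $\omega_{X'}$ shows that $X'$ has canonical singularities. So $X$ is klt by \cite[Proposition 5.20]{KM}.
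\end{proof}

For terminal foliations we can also prove that $K_X$ is $\bQ$-Cartier. The idea of lifting the Chern class of the normal sheaf to the first cohomology of the conormal sheaf comes from Baum--Bott theory \cite{BB}; it is used on singular varieties in \cite{Dru}. In our situation the conormal sheaf is a canonical sheaf, so this cohomology group vanishes.

\begin{theorem}\label{thm.terminal}
Let $\sF$ be a log terminal (for instance, terminal) foliation of codimension one on a normal variety $X$. Then $K_X$ is $\bQ$-Cartier and $X$ is klt.
\end{theorem}

\begin{proof}
We may assume that $X$ is affine and $K_\sF\sim_\bQ0$. The hypothesis passes to the index one cover of $K_\sF$ by Lemma \ref{lem.covers}(b), and the conclusion descends from it. So we may assume that $K_\sF\sim0$.

Take $\pi:Y\to X$ as in Lemma \ref{lem.model} with $\Delta=0$. By Proposition \ref{prop.crepant}, $\pi$ has no exceptional divisors. Thus $Y$ is $\bQ$-factorial and klt, and $\sF_Y$ is log terminal with $K_{\sF_Y}\sim0$. We have an exact sequence of reflexive sheaves
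\begin{equation}\label{eq.conormal}
0\to\omega_Y\to\Omega^{[1]}_Y\to\sF_Y^\vee .
\end{equation}

\begin{claim}\label{claim.surjective}
The last map of \eqref{eq.conormal} is surjective on an open set $U$ whose complement has codimension at least three.
\end{claim}

\begin{proof}[Proof of claim]
In codimension two, $Y$ is \'etale locally a quotient $V/G$, where $V$ is smooth and $G$ is a finite group acting freely in codimension one. This follows from \cite[Proposition 9.3]{GKKP} and Artin approximation. Taking $G$-invariants is exact, so it suffices to show that the induced foliation $\sF_V$ is regular in codimension two. By Lemma \ref{lem.covers}(b), $\sF_V$ is log terminal.

Let $\theta$ be a local generator of the conormal sheaf of $\sF_V$. Suppose that its zero set has a component $\Sigma$ of codimension two. Near a general point of $\Sigma$, choose analytic coordinates in which $\Sigma$ has ideal $I=(x,y)$, and write
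\[
\theta=f\,dx+g\,dy+\sum c_i\,dz_i,\qquad f,g,c_i\in I.
\]
We show that the coordinates can be chosen so that all $c_i$ lie in $I^2$. If $d\theta$ vanishes along $\Sigma$, then $\partial_xc_i$ and $\partial_yc_i$ lie in $I$, and this already holds.

Otherwise we use Kupka's argument \cite{Kup}. Differentiating $\theta\wedge d\theta=0$ gives $d\theta\wedge d\theta=0$. So near a general point of $\Sigma$, the kernel of $d\theta$ is an integrable subbundle of corank two. For a vector field $v$ in this kernel, contracting $\theta\wedge d\theta=0$ gives $\theta(v)=0$, and then $L_v\theta=0$. Hence $\theta$ is the pullback of a form on a surface by a submersion, and $\Sigma$ is a fiber. In coordinates adapted to this submersion, all $c_i$ are zero.

Now let $E$ be the exceptional divisor of the blowup of $\Sigma$. As a section of $\Omega^1(\log E)$, the form $\theta$ vanishes along $E$ to some order $k\ge2$. The log discrepancy of $E$ with respect to $V$ is $2$. So Lemma \ref{lem.logforms} gives $A(E)=2-k\le0$, a contradiction.
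\end{proof}

Choose $l>0$ such that $\sL=\omega_Y^{[l]}$ is invertible. Where $Y$ is smooth and $\sF_Y$ is regular, the Lie derivative defines Bott's partial connection on the conormal sheaf $\omega_Y$, and hence on $\sL$. By reflexivity this extends to a partial connection $\sL\to\sF_Y^\vee\otimes\sL$ on all of $Y$.

By Claim \ref{claim.surjective}, it lifts locally on $U$ to a connection $\sL\to\Omega_Y^{[1]}\otimes\sL$. Two lifts differ by a section of $\omega_Y$. So the obstruction to a lift over $U$ lies in $H^1(U,\omega_Y)$.

The sheaf $\omega_Y$ is Cohen--Macaulay and $Y\setminus U$ has codimension at least three. Therefore $H^1(U,\omega_Y)=H^1(Y,\omega_Y)$. This group is zero by Grauert--Riemenschneider vanishing, since $Y$ has rational singularities and $X$ is affine. Hence a lift exists over $U$, and by reflexivity over $Y$.

Its local connection forms extend to a resolution $\widetilde Y$ of $Y$ by Theorem \ref{thm.extension}(a). So the pullback of $\sL$ to $\widetilde Y$ has a connection, and therefore has degree zero on every complete curve. Thus $K_Y$ is numerically trivial over $X$. By the relative basepoint-free theorem \cite[Theorem 3.24]{KM}, $K_X$ is $\bQ$-Cartier and $K_Y=\pi^*K_X$. As $Y$ is klt, so is $X$.
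\end{proof}

Example \ref{ex.toric} shows that $K_X$ need not be $\bQ$-Cartier when $\sF$ is only canonical. Those examples do have rational singularities, and we expect this in general.

\begin{conjecture}\label{conj}
Every normal variety carrying a canonical foliation of codimension one has rational singularities.
\end{conjecture}

By Theorem \ref{thm.canonical}, it would be enough to prove that such a variety is Cohen--Macaulay. The proof of Theorem \ref{thm.terminal} does not apply, because a canonical foliation may be singular in codimension two and then Claim \ref{claim.surjective} fails.

\end{document}
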